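\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{fact}{Fact}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newenvironment{proof}{{\noindent\it Proof}\quad}{\hfill $\square$\par}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Polynomial Self-Maps of Spheres of Every Degree\\ from Para-Unitary Products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Wood showed in 1968 that an odd-dimensional sphere has polynomial self-maps of every Brouwer degree. For even-dimensional spheres, Turiel obtained every odd degree in 2007. The nonzero even degrees remained open, even for $S^2$. We construct an explicit polynomial map $S^n\to S^n$ of Brouwer degree $2$ for every even $n$. Its algebraic degree is at most $6$, and algebraic degree $4$ suffices for $n=2$. It follows that every continuous self-map of every sphere is homotopic to a polynomial map. The construction multiplies a vector of polynomials by a para-unitary matrix, chosen so that the norm of the vector can be divided out. Moreover, let $n,k\ge2$ and suppose that a nonconstant polynomial map $S^n\to S^k$ exists. We prove that a smooth map $S^n\to S^k$ is then a $C^\infty$ limit of polynomial maps if and only if it is homotopic to one. In particular, polynomial maps are dense in $C^\infty(S^n,S^k)$ for all $2\le n\le k$.
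\end{abstract}

\section{Introduction}

A map $S^n\to S^k$ between unit spheres is called polynomial if its components are restrictions of real polynomials. Equivalently, it is a list of $k+1$ polynomials whose squares add up to $1$ on $S^n$. The Hopf fibrations are the best known examples. The question of which homotopy classes contain such maps goes back to Baum \cite{Baum} and Wood \cite{Wood}, and is surveyed in \cite[Chapter 13]{BCR}.

The first case to consider is $k=n$, where a homotopy class is determined by its Brouwer degree. Wood \cite{Wood} realized every degree when $n$ is odd, and left the case of even $n$ open. Turiel \cite{Turiel} realized every odd degree when $n$ is even. To the best of our knowledge, no polynomial self-map of nonzero even degree was known on any even-dimensional sphere. The existence of a polynomial map $S^2\to S^2$ of degree $2$ is the usual form of this problem.

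Polynomial maps to spheres can be very rigid. Every polynomial map $S^n\to S^{n-1}$ is constant when $n$ is a power of $2$ \cite{Wood}, and every polynomial map from the torus $(S^1)^n$ to $S^n$, $n\ge2$, is null-homotopic \cite{Loday}. Much more is known for regular maps, whose components are rational functions without real poles. Bochnak and Kucharz \cite{BK} proved in 2022 that a smooth map to a sphere is a limit of regular maps as soon as it is homotopic to one. They deduced that regular maps are dense in $C^\infty(S^n,S^n)$. These results allow denominators, and give no polynomial maps.

In this paper, we settle the degree problem. We construct a polynomial map of degree $2$ on each even-dimensional sphere, and all remaining degrees follow by composition. We also prove a polynomial counterpart of the theorem of Bochnak and Kucharz for maps between spheres. Together, the two results give a Weierstrass approximation theorem for maps $S^n\to S^n$, $n\ge2$.

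The method comes from sequence design. A Golay complementary pair \cite{Golay} is a pair of polynomials whose squared moduli have a constant sum on the circle. Budi\v{s}in and Spasojevi\'c \cite{BS} generated such pairs over QAM constellations by products of para-unitary (PU) matrices. Wang, Xue and Gong \cite{WXG} observed that real weighted sums of matrices of quaternion type are unitary up to a scalar. Such a sum can therefore be inserted as a factor in a multivariable PU product, and its weights can be chosen to suit another purpose. We use this idea with weights that are polynomials on the sphere. We start from a rational map of degree $2$ with denominator $F$. We then choose the weights of one PU factor so that the numerator, after multiplication by this factor, takes a very simple form modulo $F$. At that point the denominator can be removed.

Three other ingredients have earlier sources. The identity $A^2+(1-h^2)|B|^2=1$ satisfied by our weights is familiar from quantum signal processing \cite{LYC}. The use of reflections to remove denominators from sums of squares goes back to Cassels \cite{Cassels}. Our density proof adapts the Lie algebra argument for polynomial loops in \cite[Section 3.5]{PS}.

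The remaining sections are arranged as follows. Section 2 fixes the notation and recalls the known results. Section 3 states the main results in Theorems \ref{thm:two}--\ref{thm:approx}. Section 4 derives their consequences and compares them with earlier work. The proofs occupy the next three sections: Section 5 develops the PU tools, Section 6 treats the maps of degree $2$, and Section 7 treats approximation. Section 8 lists what remains open.

\section{Preliminaries}

We use the following notation.
\begin{itemize}
\item $S^n\subset\R^{n+1}$ is the unit sphere, and $\ip{\cdot}{\cdot}$ is the real inner product. We identify $\C^m$ with $\R^{2m}$, so that $\ip{x}{y}=\re\sum_j x_j\overline{y}_j$.
\item $\mathcal{P}_n$ is the ring of real polynomial functions on $S^n$. A complex polynomial function is an element of $\mathcal{P}_n+i\mathcal{P}_n$.
\item $\deg f$ is the Brouwer degree of a map $f:S^n\to S^n$.
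\item $R_v=I-2vv^T$ is the reflection determined by a unit vector $v$.
\item For even $n=2m$, a point of $S^n$ is written as $(x,h)\in\C^m\times\R$. We put $e=(1,0,\dots,0)\in\C^m$ and
\[
F=1+h^2,\qquad\text{so that}\qquad |x|^2=1-h^2=2-F .
\]
\end{itemize}

\subsection{Polynomial Maps and PU Matrices}

The \emph{algebraic degree} of a real or complex polynomial function on $S^n$ is the least degree of a polynomial that restricts to it. For $n\ge2$, the algebraic degree of a product of nonzero functions is the sum of their algebraic degrees. Indeed, leading forms multiply modulo the sum of the squares of the $n+1$ coordinates, and this quadratic form is irreducible over $\C$. The algebraic degree of a map is the largest algebraic degree of its components.

\begin{definition}
A vector $N\in\mathcal{P}_n^{k+1}$ is \emph{complementary with norm $G$} if $G\in\mathcal{P}_n$ is positive and $|N|^2=G^2$ on $S^n$. A square matrix $U$ of real or complex polynomial functions is a \emph{PU matrix} if $U^\dagger U=I$ on $S^n$.
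\end{definition}

A complementary vector defines a regular map $N/G:S^n\to S^k$. Polynomial maps are the complementary vectors with norm $1$. For $n=1$, PU matrices are the para-unitary matrices of signal processing.

\subsection{Known Results}

\begin{fact}[Wood \cite{Wood}]\label{fact:wood}
If $n$ is odd, then for every $d\in\Z$ there is a polynomial map $S^n\to S^n$ of Brouwer degree $d$.
\end{fact}

\begin{fact}[Turiel \cite{Turiel}]\label{fact:turiel}
If $n\ge2$ is even, then for every odd $d\in\Z$ there is a polynomial map $S^n\to S^n$ of Brouwer degree $d$.
\end{fact}

The maps in these two facts can be given by homogeneous polynomials of a common degree. Such a map is even or odd. On an even-dimensional sphere, an even map has degree $0$, because the antipodal map has degree $-1$. An odd map has odd degree by Borsuk's theorem. So a map of degree $2$ has to mix the two parities, and it cannot be found among homogeneous maps.

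We also need the smooth version of the Stone--Weierstrass theorem.

\begin{fact}[Nachbin \cite{Nachbin}]\label{fact:nachbin}
Let $M$ be a compact smooth manifold, and let $\mathcal{A}$ be a subalgebra of $C^\infty(M,\R)$ that contains the constants and separates points. Suppose that for each nonzero tangent vector, some element of $\mathcal{A}$ has nonzero derivative along it. Then $\mathcal{A}$ is dense in the $C^\infty$ topology.
\end{fact}

\section{Main Results}

We first give the construction of degree $2$, and then state the approximation theorem.

\subsection{Polynomial Maps of Every Degree}

\begin{definition}[Vectors $N$, $v$ and $W$]\label{def:NvW}
Let $n=2m\ge2$ and $\lambda=(1-i\sqrt7)/4$. Define polynomial functions from $S^n$ to $\C^m\times\R=\R^{n+1}$ by
\[
N=\bigl(2\ip{x}{e}x-|x|^2e,\ 2h\bigr),\qquad
v=\Bigl(\frac{1+\lambda F}{\sqrt2}\,x,\ \frac{hF}{2}\Bigr),\qquad
W=N-2\ip{v}{N}v .
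\]
The real coordinates of $W$ are denoted by $W_1,\dots,W_{n+1}$, where $W_1$ is the coordinate along $(e,0)$.
\end{definition}

\begin{theorem}\label{thm:two}
For every even $n\ge2$, the quotients
\[
\theta=\frac{-W_1+iW_{n+1}}{(1+ih)^2}\qquad\text{and}\qquad \frac{W_j}{F}\quad(2\le j\le n)
\]
are polynomial functions on $S^n$ of algebraic degree at most $6$. Moreover,
\[
\Phi=\Bigl(\re\theta,\ \frac{W_2}{F},\ \dots,\ \frac{W_n}{F},\ \im\theta\Bigr)
\]
maps $S^n$ to $S^n$, and $\deg\Phi=\pm2$.
\end{theorem}

Theorem \ref{thm:two} is proved in Subsection 6.2. It supplies the case missing from Facts \ref{fact:wood} and \ref{fact:turiel}.

\begin{theorem}\label{thm:all}
For every $n\ge1$ and every $d\in\Z$, there is a polynomial map $S^n\to S^n$ of Brouwer degree $d$. Hence every continuous map $S^n\to S^n$ is homotopic to a polynomial map.
\end{theorem}

On $S^2$, the same method with $2\times2$ matrices gives a shorter formula.

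\begin{example}\label{ex:quartic}
Identify $S^2$ with $\C P^1$ by sending a unit vector $(u_1,u_2)\in\C^2$ to
\[
(x,h)=\bigl(2\overline{u}_1u_2,\ |u_1|^2-|u_2|^2\bigr).
\]
Let $\omega=(1+i\sqrt3)/2$, and put
\[
P_\pm=u_1u_2+\frac{1\mp ih}{4}\Bigl(\overline{\omega}\,(u_1-u_2)^2\pm i\omega\,(u_1^2-u_2^2)\Bigr).
\]
Then $|P_+|^2+|P_-|^2=1/2$, and
\[
(x,h)\longmapsto\bigl(4\overline{P}_+P_-,\ 2|P_+|^2-2|P_-|^2\bigr)
\]
is a polynomial map $S^2\to S^2$ of Brouwer degree $2$ and algebraic degree at most $4$. This is verified in Subsection 6.3.
\end{example}

\subsection{Approximation by Polynomial Maps}

\begin{theorem}\label{thm:approx}
Let $n,k\ge2$, and suppose that there is a nonconstant polynomial map $S^n\to S^k$. For a smooth map $f:S^n\to S^k$, the following are equivalent.
\begin{enumerate}
\item[(1)] $f$ is a limit of polynomial maps $S^n\to S^k$ in the $C^\infty$ topology.
\item[(2)] $f$ is homotopic to a polynomial map.
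\end{enumerate}
\end{theorem}

Theorem \ref{thm:approx} is proved in Subsection 7.2. If every polynomial map $S^n\to S^k$ is constant, then only constant maps are limits, so the hypothesis is necessary. The theorem also fails for $n=k=1$, where the polynomial maps are the maps $z\mapsto cz^d$ with $|c|=1$.

\begin{corollary}\label{cor:dense}
Polynomial maps are dense in $C^\infty(S^n,S^k)$ for all $2\le n\le k$, and also for $(n,k)=(3,2)$. In these cases every continuous map is a uniform limit of polynomial maps.
\end{corollary}

\section{Consequences and Comparisons}

In this section, we deduce Theorem \ref{thm:all} and Corollary \ref{cor:dense} from Theorems \ref{thm:two} and \ref{thm:approx}. Table \ref{tab:compare} places them beside the earlier results.

\begin{table}[h]
\centering
\caption{Self-maps of $S^n$ for $n\ge2$}\label{tab:compare}
\begin{tabular}{|l|c|c|c|c|}\hline
 & Maps & Dimension & Brouwer degrees & Density\\\hline
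Wood \cite{Wood} & polynomial & odd & all & --\\\hline
Turiel \cite{Turiel} & polynomial & even & odd & --\\\hline
Bochnak--Kucharz \cite{BK} & regular & all & all & $C^\infty$\\\hline
This paper & polynomial & all & all & $C^\infty$\\\hline
\end{tabular}
\end{table}

\medskip
\begin{proof}(Theorem \ref{thm:all})
By Fact \ref{fact:wood}, we may assume that $n$ is even. Constant maps have degree $0$. After composing $\Phi$ with a constant reflection if necessary, we have $\deg\Phi=2$. Write $d\ne0$ as $2^jd'$ with $d'$ odd, and let $T$ be a polynomial map of degree $d'$ from Fact \ref{fact:turiel}. The composition of $T$ with $j$ copies of $\Phi$ is polynomial and has degree $d$. The last assertion follows because the degree classifies self-maps of $S^n$ up to homotopy.
\end{proof}

\medskip
\begin{proof}(Corollary \ref{cor:dense})
For $n\le k$, the inclusion $S^n\to S^k$ is a nonconstant polynomial map. Every map is null-homotopic if $n<k$, and Theorem \ref{thm:all} applies if $n=k$. For $(n,k)=(3,2)$, the quadratic Hopf map generates $\pi_3(S^2)$. Precomposing it with the maps of Fact \ref{fact:wood} gives all its multiples. In each case every homotopy class contains a polynomial map, so Theorem \ref{thm:approx} gives density. Finally, continuous maps are uniform limits of smooth maps.
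\end{proof}

\section{Complementary Vectors and PU Matrices}

This section provides two tools. The first produces PU matrices from weighted sums. The second turns a complementary vector with norm $F$ into one with norm $1$.

\subsection{PU Matrices from Weighted Sums}

For complex polynomial functions $\alpha$ and $\beta$, put
\[
Q(\alpha,\beta)=\begin{bmatrix}\alpha&\overline{\beta}\\ \beta&-\overline{\alpha}\end{bmatrix}.
\]
This is a sum of four constant matrices of quaternion type, weighted by the real and imaginary parts of $\alpha$ and $\beta$. As in \cite[Lemma 1]{WXG},
\begin{equation}\label{eq:quat}
Q(\alpha,\beta)^\dagger Q(\alpha,\beta)=(|\alpha|^2+|\beta|^2)\,I .
\end{equation}
Products of PU matrices are PU matrices, and multiplication by a PU matrix preserves the norm of a vector.

\begin{lemma}\label{lem:weights}
The two pairs
\[
(A_1,B_1)=\Bigl(\frac F2,\ \frac{h+i\sqrt3}{2}\Bigr),\qquad
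(A_2,B_2)=\Bigl(\frac{hF}{2},\ \frac{1+\lambda F}{\sqrt2}\Bigr)
\]
satisfy $A^2+(1-h^2)|B|^2=1$ for real $h$. For either pair, $Q(A,Bx)$ is a PU matrix on $S^2$. For every even $n$, $(Bx,A)$ is a polynomial map $S^n\to S^n$, and $R_{(Bx,A)}$ is a PU matrix on $S^n$.
\end{lemma}

\begin{proof}
For the first pair, $(1+h^2)^2+(1-h^2)(3+h^2)=4$. For the second, $\re\lambda=1/4$ and $|\lambda|^2=1/2$ give $4|B_2|^2=2+F+F^2$. Hence
\[
4A_2^2+4(1-h^2)|B_2|^2=(F-1)F^2+(2-F)(2+F+F^2)=4 .
\]
The other assertions follow from $|x|^2=1-h^2$ and (\ref{eq:quat}).
\end{proof}

\medskip
Thus the first column of $Q(A,Bx)$ makes sense on every even-dimensional sphere, and its reflection replaces the $2\times2$ matrix. The vector $v$ in Definition \ref{def:NvW} is $(B_2x,A_2)$. Its weights were chosen so that
\begin{equation}\label{eq:vmod}
v\equiv\bigl(x/\sqrt2,\ 0\bigr)\pmod F .
\end{equation}
Here and below, congruences are taken coordinatewise in $\mathcal{P}_n$.

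\subsection{Removing the Norm}

\begin{lemma}\label{lem:remove}
Let $n$ be even, and let $W\in\mathcal{P}_n^{n+1}$ be any complementary vector with norm $F$ such that
\[
W\equiv(-2,0,\dots,0,2h)\pmod F .
\]
Then $\theta=(-W_1+iW_{n+1})/(1+ih)^2$ and $M_j=W_j/F$ $(2\le j\le n)$ are polynomial functions, and $|\theta|^2+\sum_{j=2}^nM_j^2=1$.
\end{lemma}

\begin{proof}
The $M_j$ are polynomial by assumption. Put $\sigma=1-\sum_{j=2}^nM_j^2$ and $\zeta=-W_1+iW_{n+1}$. The identity $|W|^2=F^2$ becomes $|\zeta|^2=F^2\sigma$.

By the congruence, $\zeta=2(1+ih)+F\mu$ for a complex polynomial function $\mu$. Since $F=(1+ih)(1-ih)$, we have
\[
\zeta=(1+ih)\eta,\qquad\text{where}\quad \eta=2+(1-ih)\mu .
\]
Therefore $\eta\overline{\eta}=F\sigma$. Substituting $\overline{\eta}=2+(1+ih)\overline{\mu}$ gives
\[
2\eta=F\sigma-(1+ih)\overline{\mu}\eta=(1+ih)\bigl((1-ih)\sigma-\overline{\mu}\eta\bigr).
\]
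So $\theta=\eta/(1+ih)$ is polynomial, and $|\theta|^2=|\eta|^2/F=\sigma$.
\end{proof}

\section{Construction of the Maps of Degree Two}

Throughout this section $n$ is even, and $N$, $v$, $W$ are as in Definition \ref{def:NvW}. We show that $W=R_vN$ satisfies the hypothesis of Lemma \ref{lem:remove}, and we follow the Brouwer degree through each step.

\subsection{The Complementary Vectors $N$ and $W$}

\begin{lemma}\label{lem:N}
The vector $N$ is complementary with norm $F$, and $\deg(N/F)=\pm2$.
\end{lemma}

\begin{proof}
Put $g(x)=2\ip{x}{e}x-|x|^2e$. Expanding gives $|g(x)|^2=|x|^4$. Hence $|N|^2=(1-h^2)^2+4h^2=F^2$.

Let $f=N/F$, and let $e'\in\R^n$ be a unit vector orthogonal to $e$. The equation $f(x,h)=(e',0)$ means that $h=0$ and $2\ip{x}{e}x=e+e'$. Its solutions are the two points $(\pm(e+e')/\sqrt2,\,0)$.

The map $f$ preserves the equator $h=0$. On the equator it acts by
\[
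e\cos\vartheta+y\sin\vartheta\longmapsto e\cos2\vartheta+y\sin2\vartheta\qquad(y\perp e,\ |y|=1),
\]
which is a local diffeomorphism at $\vartheta=\pi/4$. The last coordinate $2h/F$ has derivative $2$ at $h=0$. So $((e+e')/\sqrt2,\,0)$ is a regular point of $f$.

The involution $(x,h)\mapsto(-x,h)$ exchanges the two solutions and leaves $f$ unchanged. It preserves orientation because $n$ is even. Thus both solutions are regular points with the same local degree, and $\deg f=\pm2$.
\end{proof}

\begin{lemma}\label{lem:W}
The vector $W$ is complementary with norm $F$. It satisfies
\[
W\equiv(-2e,\ 2h)\pmod F\qquad\text{and}\qquad\deg(W/F)=\pm2 .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:weights}, $R_v$ is a PU matrix. So $W=R_vN$ has norm $F$ by Lemma \ref{lem:N}.

Modulo $F$ we have $|x|^2\equiv2$, and hence $N\equiv(2\ip{x}{e}x-2e,\ 2h)$. By (\ref{eq:vmod}),
\[
\ip{v}{N}\equiv\frac{1}{\sqrt2}\bigl(4\ip{x}{e}-2\ip{x}{e}\bigr)=\sqrt2\,\ip{x}{e}.
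\]
Therefore
\[
W\equiv\bigl(2\ip{x}{e}x-2e,\ 2h\bigr)-\bigl(2\ip{x}{e}x,\ 0\bigr)=(-2e,\ 2h).
\]

To find the degree, consider the map $S^n\times S^n\to S^n$ given by $(p,z)\mapsto R_pz$. For fixed $p$ it is a reflection, so it has degree $-1$ in $z$. For fixed $z$ it is an even map of an even-dimensional sphere, so it has degree $0$ in $p$. The group $H_n(S^n\times S^n)$ is the direct sum of the groups $H_n$ of the two factors. It follows that
\[
\deg(W/F)=0\cdot\deg v-\deg(N/F)=\pm2 ,
\]
as claimed.
\end{proof}

\subsection{Proof of Theorem \ref{thm:two}}

By Lemmas \ref{lem:W} and \ref{lem:remove}, $\Phi$ is a polynomial map $S^n\to S^n$. The vectors $N$ and $v$ have algebraic degree at most $2$ and $3$, so $W$ has algebraic degree at most $8$. We divide by $F$ or by $(1+ih)^2$, each of algebraic degree $2$. Hence $\Phi$ has algebraic degree at most $6$.

For $0\le s\le1$, put
\[
\theta_s=\frac{1-ish}{1+ish}\cdot\frac{-W_1+iW_{n+1}}{F},\qquad
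\Phi_s=\Bigl(\re\theta_s,\ \frac{W_2}{F},\ \dots,\ \frac{W_n}{F},\ \im\theta_s\Bigr).
\]
The first factor of $\theta_s$ has modulus $1$, so $\Phi_s$ is a homotopy of maps $S^n\to S^n$. We have $\Phi_1=\Phi$, while $\Phi_0$ is $W/F$ with the sign of its first coordinate changed. By Lemma \ref{lem:W}, $\deg\Phi=\pm2$. \hfill$\square$

\subsection{Verification of Example \ref{ex:quartic}}

We have $|u_1|^2=(1+h)/2$ and $|u_2|^2=(1-h)/2$, so the pair $(u_1^2,u_2^2)$ has squared norm $F/2$. Multiply it by the PU matrix $\operatorname{diag}(1,-1)\,Q(A_1,\overline{B}_1x)$:
\[
\begin{bmatrix}p\\ q\end{bmatrix}
=\begin{bmatrix}F/2&B_1\overline{x}\\ -\overline{B}_1x&F/2\end{bmatrix}
\begin{bmatrix}u_1^2\\ u_2^2\end{bmatrix}.
\]
Then $|p|^2+|q|^2=F/2$. Using $\overline{x}u_2^2=(1-h)u_1u_2$, $xu_1^2=(1+h)u_1u_2$ and $h^2=F-1$, we obtain
\[
p=\frac F2(u_1^2-u_1u_2)+(\omega+\overline{\omega}h)u_1u_2,\qquad
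q=\frac F2(u_2^2-u_1u_2)+(\omega-\overline{\omega}h)u_1u_2 .
\]
It follows that
\[
\frac{\overline{\omega}(p+q)\pm i\omega(p-q)}{2}=(1\pm ih)P_\pm .
\]
The two expressions on the left are obtained from $(p,q)$ by a constant unitary matrix. Hence $F(|P_+|^2+|P_-|^2)=F/2$, which is the claimed identity.

For $|c|=1$ we have $P_\pm(cu)=c^2P_\pm(u)$. So the map $[P_+:P_-]$ from $\C P^1$ to $\C P^1$ is well defined and pulls the Hopf line bundle back to its square. Thus it has degree $2$.

Finally, the terms of $P_\pm$ have bidegree $(2,0)$ or $(3,1)$ in $(u,\overline{u})$. Therefore $\overline{P}_+P_-$ and $|P_\pm|^2$ are polynomials of degree at most $4$ in the products $u_a\overline{u}_b$. These products are affine functions on $S^2$, which completes the verification.

\section{Density of PU Products}

In this section $n,k\ge2$, and $\varphi:S^n\to S^k$ is a nonconstant polynomial map. We show that the real PU matrices of order $k+1$ are plentiful enough to approximate every homotopy.

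\subsection{The Lie Algebra of the PU Matrices}

Let $\Gamma$ be the closure of the group of real PU matrices of order $k+1$ in $C^\infty(S^n,O(k+1))$. It is a closed subgroup. Put
\[
\mathfrak{g}=\bigl\{X\in C^\infty(S^n,\mathfrak{so}(k+1)) : \exp(sX)\in\Gamma\ \text{for all}\ s\in\R\bigr\}.
\]

\begin{lemma}\label{lem:lie}
The set $\mathfrak{g}$ is a closed Lie subalgebra that contains the constants. If $X\in\mathfrak{g}$, then $UXU^T\in\mathfrak{g}$ for every real PU matrix $U$, and $X\circ\psi\in\mathfrak{g}$ for every polynomial map $\psi:S^n\to S^n$.
\end{lemma}

\begin{proof}
Clearly $\mathfrak{g}$ contains the constants and is stable under real scalars. It is closed because $\Gamma$ is closed. In every unital Banach algebra,
\[
e^{X+Y}=\lim_{j\to\infty}\bigl(e^{X/j}e^{Y/j}\bigr)^j,\qquad
e^{[X,Y]}=\lim_{j\to\infty}\bigl(e^{X/j}e^{Y/j}e^{-X/j}e^{-Y/j}\bigr)^{j^2}.
\]
Apply these formulas in the algebra of $C^r$ matrix functions on $S^n$, for every $r$. They show that $\mathfrak{g}$ is stable under sums and brackets.

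Conjugation by $U$ and precomposition with $\psi$ are continuous, preserve PU matrices, and commute with the exponential. So they preserve $\mathfrak{g}$.
\end{proof}

\medskip
The entries of $R_\varphi$ are even functions of $\varphi$. To pass from even functions to all functions, we need one self-map that has no parity.

\begin{lemma}\label{lem:parity}
For every $n\ge2$, there are a polynomial map $\psi:S^n\to S^n$ and a point $p\in S^n$ such that $\psi(-p)\ne\psi(p)$ and $\psi(-p)\ne-\psi(p)$.
\end{lemma}

\begin{proof}
See Appendix A.
\end{proof}

\begin{lemma}\label{lem:full}
We have $\mathfrak{g}=C^\infty(S^n,\mathfrak{so}(k+1))$.
\end{lemma}

\begin{proof}
Let $E_{ab}=e_ae_b^T-e_be_a^T$, where $e_1,\dots,e_{k+1}$ is the standard basis of $\R^{k+1}$. Put
\[
\mathcal{A}=\{\alpha\in C^\infty(S^n,\R):\alpha E_{12}\in\mathfrak{g}\}.
\]
This is a closed subspace that contains the constants. It is stable under precomposition with polynomial self-maps of $S^n$, and in particular with $O(n+1)$.

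\emph{Step 1: $\mathcal{A}$ is an algebra, and $\mathfrak{g}$ consists of the skew matrices with entries in $\mathcal{A}$.}
Conjugating by permutation matrices shows that, for $a\ne b$, we have $\alpha E_{ab}\in\mathfrak{g}$ exactly when $\alpha\in\mathcal{A}$. For $\delta\in\{\pm1\}^{k+1}$, let $D_\delta$ be the diagonal matrix with entries $\delta_a$. If $X\in\mathfrak{g}$ and $a\ne b$, then
\[
X_{ab}E_{ab}=2^{-(k+1)}\sum_{\delta}\delta_a\delta_b\,D_\delta XD_\delta\in\mathfrak{g}.
\]
So the entries of $X$ lie in $\mathcal{A}$. Since $k+1\ge3$, the identity $[\alpha E_{12},\beta E_{23}]=\alpha\beta E_{13}$ shows that $\mathcal{A}$ is an algebra.

\emph{Step 2: $\mathcal{A}$ contains a nonconstant function.}
For each constant $E\in\mathfrak{so}(k+1)$, we have $R_\varphi ER_\varphi\in\mathfrak{g}$. Suppose that all these matrices are constant. Then $R_{\varphi(p')}R_{\varphi(p)}$ commutes with $\mathfrak{so}(k+1)$ for all $p,p'$, so it equals $\pm I$. It equals $I$ when $p=p'$, and hence always, by connectedness. So $\varphi(p')=\pm\varphi(p)$, and connectedness makes $\varphi$ constant. This is a contradiction.

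\emph{Step 3: $\mathcal{A}$ separates points.}
Write $p\sim p'$ if $\alpha(p)=\alpha(p')$ for all $\alpha\in\mathcal{A}$. This equivalence relation is preserved by $O(n+1)$, and by the map $\psi$ of Lemma \ref{lem:parity}.

Suppose that two equivalent points are at spherical distance $\gamma$ with $0<\gamma<\pi$. Then all pairs at distance $\gamma$ are equivalent. Let $p,p'$ be at distance $\varepsilon$, where $0<\varepsilon<2\min(\gamma,\pi-\gamma)$. The points equidistant from $p$ and $p'$ form a sphere of dimension $n-1\ge1$. On this connected set, the distance to $p$ takes every value in $[\varepsilon/2,\pi-\varepsilon/2]$. So some point is at distance $\gamma$ from both $p$ and $p'$, and $p\sim p'$. Thus the equivalence classes are open, and there is only one class. This contradicts Step 2.

Now suppose that $p\sim-p$ for some $p$. Then this holds for all $p$, and hence $\psi(p)\sim\psi(-p)$ for all $p$. By Lemma \ref{lem:parity}, this gives an equivalent pair at a distance strictly between $0$ and $\pi$, which we have just excluded.

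\emph{Step 4: conclusion.}
By Step 2, some element of $\mathcal{A}$ has nonzero derivative along some unit tangent vector. The group $O(n+1)$ is transitive on unit tangent vectors, so this holds for each of them. By Fact \ref{fact:nachbin}, $\mathcal{A}$ is dense. Since it is closed, $\mathcal{A}=C^\infty(S^n,\R)$, and Step 1 finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:approx}}

Two maps to $S^k$ that are never antipodal are homotopic, so (1) implies (2).

Conversely, let $f$ be homotopic to a polynomial map $P$. Choose a smooth homotopy and subdivide it. We obtain smooth maps $P=f_0,f_1,\dots,f_l=f$ such that $c_j=\ip{f_{j-1}}{f_j}>0$ everywhere. Put
\[
X_j=\kappa(c_j)\,\bigl(f_jf_{j-1}^T-f_{j-1}f_j^T\bigr),\qquad
\kappa(c)=\frac{\arccos c}{\sqrt{1-c^2}} .
\]
The function $\kappa$ extends analytically to a neighbourhood of $c=1$, so $X_j$ is smooth. At each point, $\exp X_j$ is the rotation through the angle $\arccos c_j$ that carries $f_{j-1}$ to $f_j$. Hence
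\[
f=VP,\qquad\text{where}\quad V=\exp X_l\cdots\exp X_1 .
\]
By Lemma \ref{lem:full}, $V\in\Gamma$. So $V$ is the $C^\infty$ limit of a sequence of real PU matrices $U_r$. Each $U_rP$ is a polynomial map $S^n\to S^k$, and $U_rP\to f$ in the $C^\infty$ topology. \hfill$\square$

\section{Concluding Remarks}

We have shown that every element of $\pi_n(S^n)$ is represented by a polynomial map, which completes the results of Wood and Turiel. The missing degree $2$ comes from a single PU factor whose weights are prescribed modulo the denominator of a rational map. Products of PU factors then show that, for $n\ge2$, every smooth self-map of $S^n$ is a $C^\infty$ limit of polynomial self-maps.

For $n>k\ge2$, Theorem \ref{thm:approx} reduces the approximation problem to two questions, which we do not answer in general. The first is whether a nonconstant polynomial map $S^n\to S^k$ exists. This is understood for quadratic forms \cite{Yiu}, but we do not know the answer for polynomial maps $S^{48}\to S^{47}$; see \cite{CL}. The second is which classes of $\pi_n(S^k)$ are polynomial. By Theorem \ref{thm:all}, these classes are closed under integer multiples, and it would be interesting to know whether they always form a subgroup.

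\appendix
\section{Proof of Lemma \ref{lem:parity}}

Suppose first that $n$ is even. Take $\psi=(B_1x,A_1)$ from Lemma \ref{lem:weights}, and $p=(e,0)$. Then $\psi(\pm p)=(\pm i\sqrt3\,e/2,\ 1/2)$. These two points are neither equal nor opposite.

Now let $n=2m+1\ge3$. Write a point of $S^n$ as $p=(z,y)\in\C\times\C^m$, and put $t=|z|^2$, so that $|y|^2=1-t$. The polynomial $1-t(1-t)(1+t)^2$ is positive on $\R$. Indeed, $t(1-t)\le0$ outside $[0,1]$. On $[0,1]$ we have $t(1-t)\le1/4$ and $(1+t)^2\le4$, and these two bounds are attained at different points. Pairing conjugate roots gives a complex polynomial $A$ such that
\[
|A(t)|^2+t(1-t)(1+t)^2=1\qquad(t\in\R).
\]
Since $|A(-1)|=1$, we may normalize $A$ so that $A(-1)=1$. Define two vectors in $\C\times\C^m$ by
\[
w=\bigl(A(t),\ (1+t)zy\bigr),\qquad r=(i,\ z,0,\dots,0).
\]
Then $|w|=1$ and $|r|^2=1+t$. Moreover,
\[
\ip{w}{r}=\im A(t)+(1+t)\,t\re y_1
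\]
is divisible by $1+t$, because $\im A(-1)=0$. Hence the reflected vector
\[
\psi=w-\frac{2\ip{w}{r}}{1+t}\,r
\]
is a polynomial map $S^n\to S^n$.

The polynomial $\re A$ is not zero, so we can choose $t\in(0,1)$ with $\re A(t)\ne0$. For this $t$, the value $\re y_1$ ranges over an interval, so we can choose $p$ with $\ip{w}{r}\ne0$.

The first real coordinate of both $\psi(p)$ and $\psi(-p)$ is $\re A(t)$. So $\psi(-p)\ne-\psi(p)$. Also $w(-p)=w(p)$, while $r(p)$ and $r(-p)$ are linearly independent over $\R$ because $z\ne0$. Now $\psi(p)-w(p)$ is a nonzero real multiple of $r(p)$, and $\psi(-p)-w(p)$ is a real multiple of $r(-p)$. So $\psi(-p)\ne\psi(p)$. \hfill$\square$

\end{document}
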